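# Exact solution of Newton's problem of minimal resistance in the class of convex bodies for elongated lens-shaped bases, including the limiting case of infinite height

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve Newton's problem of minimal resistance in the class of all convex bodies when the base is a sufficiently elongated lens and the height is at least a fixed multiple, greater than one, of its half-width. The limiting problem of infinite height is included. The optimal body is unique. It is the convex hull of the base and a planar curve, which is given by an explicit system of two ordinary differential equations. Its nose is a line segment. We also prove a quadratic stability estimate.

**Keywords:** Newton's problem of minimal resistance · Convex bodies · Sufficient optimality conditions

**Mathematics Subject Classification:** 49K99 · 49Q10 · 52A15

## 1 Introduction

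In Newton's model of a rare medium, the resistance of a body with convex base $\Omega\subset\mathbb R^2$ and front surface $z=u(x,y)$ equals
$$J(u)=\int_\Omega\frac{dx\,dy}{1+|\nabla u|^2}.$$
Newton minimized $J$ among bodies of revolution. Buttazzo and Kawohl [4] proposed to minimize it over the class $C_M$ of all convex functions $u\colon\Omega\to[-M,0]$. A minimizer exists for every base and every height $M$, see [3] and the survey [2]. It has the following properties.

- $|\nabla u|\in\{0\}\cup[1,\infty)$ almost everywhere [3].
- $u$ vanishes on $\partial\Omega$ if all points of $\partial\Omega$ are regular [11].
- The graph of $u$ is developable on open sets where $u$ is $C^2$ [1], and even on those where it is $C^1$ [12].
- $u$ is not radially symmetric if $\Omega$ is a disc [1].

For the disc, there are numerical solutions [6, 14] and candidates obtained in restricted classes [7, 10, 14]. In particular, Lokutsievskiy and Zelikin [10] studied the class $E_M$ of convex hulls of the base and a curve in a vertical plane of symmetry. They constructed bodies that are locally optimal within $E_M$. Lokutsievskiy, Wachsmuth and Zelikin [9] then showed that these bodies, and several other candidates, are not optimal in $C_M$, because they contain conical parts. They also introduced the limiting problem $M=\infty$.

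The results on $C_M$ listed above are necessary conditions. Sufficient conditions are hard to obtain, since the integrand is not convex and the convexity constraint is active everywhere.

*To our knowledge, there is no planar base and no positive height for which the optimal body in $C_M$ has been determined.*

We determine it for an infinite-dimensional family of bases. These are lenses, that is, convex sets bounded by two mirror-symmetric, uniformly convex arcs which meet in two corners. Normalize the half-width to $1$ and fix $M_0>1$. If the lens is long enough, then for all $M\in[M_0,\infty]$ we show (Theorem 2) that

- the optimal body is unique and belongs to $E_M$;
- its generating curve is given by system (3) below;
- its nose is a segment, and its front surface consists of two triangles and four developable pieces, without conical parts;
- the excess resistance of any other convex body controls the square of its $L^1$ distance from the optimal one.

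No symmetry or regularity is assumed of the competitors. The theorem does not cover the disc, and we do not compute the required elongation.

The form of the candidate (Section 3) is taken from [10, 14]. The main work is the proof of global optimality. In Section 4 we find a multiplier for the convexity constraint along the rulings of the candidate and combine it with Steiner symmetrization. For general multipliers of this constraint, see [5, 8]. In Section 5 we show that the non-convex part of the integrand is dominated by the resulting positive terms. On the two triangles the multiplier vanishes, and we have to bound one partial derivative of a convex function by the other. Inequalities of this kind were studied by Plakhov and Protasov [13] in connection with local minimality. We prove the version we need directly. Section 6 relates the result to [9, 10, 12].

## 2 Notation and Preliminaries

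Fix $\kappa\ge1$ and $M_0>1$. Let $\ell_-<0<\ell_+$, and let $w\in C^2[\ell_-,\ell_+]$ satisfy
$$w(\ell_\pm)=0,\qquad w(0)=1,\qquad w'(0)=0,\qquad \kappa^{-1}\le -w''\le\kappa. \tag{1}$$
The function $w$ need not be even. We put
$$\Omega=\{(x,y):\ell_-\le x\le\ell_+,\ |y|\le w(x)\},\qquad \Omega^+=\Omega\cap\{y\ge0\},$$
and consider Newton's problem on the stretched base $\Omega_a=\{(ax,y):(x,y)\in\Omega\}$.

Let $\hat C$ be the set of closed convex functions $u\colon\Omega\to[-1,0]$, and write $\varepsilon=1/a$ and $\delta=M^{-2}$. The function $Mu(x/a,y)$ on $\Omega_a$ has resistance $aM^{-2}\mathcal J(u)$, where
$$\mathcal J(u)=\int_\Omega f(\nabla u)\,dx\,dy,\qquad f(p)=\frac1{\delta+\varepsilon^2p_1^2+p_2^2}. \tag{2}$$
Thus Newton's problem is to minimize $\mathcal J$ over $\hat C$. The value $\delta=0$ gives the limiting problem of [9], namely the minimization of $\int_{\Omega_a}|\nabla u|^{-2}$ among bodies of height $1$. Throughout, $0\le\delta\le M_0^{-2}<1$. We denote the partial derivatives of $f$ by $f_1$ and $f_2$.

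All positive constants $c,C$, the constants implied by $\lesssim$ and $\asymp$, and the meaning of "$\varepsilon$ is small" depend only on $\kappa$ and $M_0$.

We abbreviate $\omega=-w'$ and $k=-w''$. Conditions (1) imply
$$|\ell_\pm|\asymp1,\qquad |\omega|\lesssim1,\qquad w(\tau)\asymp\operatorname{dist}(\tau,\{\ell_-,\ell_+\}),\qquad w+\omega^2\asymp1.$$
The last relation follows from $1-w\le\kappa\omega^2/2$.

Deviations of gradients will be measured by $h(t)=\min(t^2,|t|)$. Note that $h(t_1+t_2)\lesssim h(t_1)+h(t_2)$ and $h(Ct)\lesssim h(t)$.

## 3 Construction of the Optimal Body

We look for a surface ruled by segments which join the point $B(\tau)=(\tau,w(\tau))$ of the base to a point $(\xi(\tau),0)$ of the axis. Along such a segment, the gradient is a constant outer normal $p(\tau)=P(\tau)\,(\omega(\tau),1)$ of $\Omega$. Put
$$m=\frac{\xi-\tau}{w},\qquad \varrho=1-\omega m,\qquad K=\frac{2(m+\varepsilon^2\omega)^2}{1+\varepsilon^2\omega^2+\delta P^{-2}}-\frac{m^2+\varepsilon^2}{2}.$$
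We consider the system
$$P'=\frac{kPm}{\varrho},\qquad \xi'=\frac{kwK}{\varrho},\qquad P(0)=1, \tag{3}$$
separately on $[0,\ell_+)$ and on $(\ell_-,0]$. The first equation expresses developability. The second is the counterpart of the optimality equation obtained for the disc in [10]. With $n=(1,m)$, direct differentiation gives
$$p'=\frac{kP}{\varrho}\,n,\qquad K=\frac{P\,f''(p)(n,n)}{2|f_2(p)|}. \tag{4}$$

**Proposition 1.** *Let $\varepsilon$ be small. Then (3) has a solution on $[0,\ell_+)$ with $m>0$ and a solution on $(\ell_-,0]$ with $m<0$, such that $\varrho>0$ and*
$$\frac1{8\kappa}\le\frac{\varrho^2}{m^2w}\le4\kappa. \tag{5}$$
*Every such solution satisfies*
$$|m|\asymp1,\qquad 1\le P\lesssim1,\qquad \varrho\asymp\xi'\asymp\sqrt w,\qquad \xi(\tau)\to\ell_\pm\ \text{ as }\tau\to\ell_\pm. \tag{6}$$

*Proof.* By reflection, it suffices to treat $[0,\ell_+)$. From $\xi=\tau+mw$ we get $m'=kK/\varrho-\varrho/w$. Put
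$$r=\frac\varrho m=\frac1m-\omega,\qquad \sigma=\frac{r^2}w,\qquad \tilde K=\frac K{m^2}.$$
Then $r'=(r+\omega)(r/w-k\tilde K/r)-k$. Hence (3) is equivalent to
$$w\sigma'=2(r+\omega)(\sigma-k\tilde K)-2kr+\sigma\omega,\qquad P'=\frac{kP}{r},$$
where $r=\sqrt{\sigma w}$ and $m=1/(r+\omega)$. For $\tau<\ell_+$, the right-hand sides are continuous in $\tau$ and smooth in $\sigma,P>0$.

In the strip $1/(8\kappa)\le\sigma\le4\kappa$ we have $1/m=\sqrt{\sigma w}+\omega\asymp1$. Since $P\ge1$, it follows that
$$\tilde K=\frac2{1+\delta P^{-2}}-\frac12+O(\varepsilon^2)\in\Big[\frac14,2\Big].$$
On the two sides of the strip we therefore have
$$w\sigma'\le(r+\omega)\Big(3\sigma-\frac1{2\kappa}\Big)<0\quad\text{if }\sigma=\frac1{8\kappa},\qquad w\sigma'\ge2(r+\omega)(\sigma-3\kappa)>0\quad\text{if }\sigma=4\kappa.$$

We now use Ważewski's shooting argument. The initial values $\sigma(0)\in[1/(8\kappa),4\kappa]$ whose solutions leave the strip through the lower side form a nonempty, relatively open set. The same holds for the upper side, and the two sets are disjoint. By connectedness, some solution never leaves the strip. It exists on all of $[0,\ell_+)$, because $(\log P)'=k/r\lesssim w^{-1/2}$ is integrable.

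The last bound also gives $P\lesssim1$. Finally, $\varrho=rm\asymp\sqrt w$, $\ \xi'=kw\tilde Km/r\asymp\sqrt w$, and $\xi=\tau+mw\to\ell_+$. ∎

Let $I=[\xi(0-),\xi(0+)]$. By (6), the endpoints of $I$ are at distance $\asymp1$ from $0$ and from $\ell_\pm$. We define a function $\hat g$ on $[\ell_-,\ell_+]$ by
$$\hat g=-1\ \text{ on }I,\qquad \hat g(\xi(\tau))=-P(\tau)w(\tau)\varrho(\tau),\qquad \hat g(\ell_\pm)=0. \tag{7}$$
Let $\hat u\in\hat C$ describe the convex hull of $\Omega\times\{0\}$ and the curve $\{(x,0,\hat g(x))\}$.

To find the structure of $\hat u$, consider the affine functions $L_\tau(Z)=p(\tau)\cdot(Z-B(\tau))$. They are nonpositive on $\Omega$, and $L_\tau(\xi(\tau),0)=\hat g(\xi(\tau))$. Differentiating this identity and using (4), we obtain $\hat g'(\xi(\tau))=p_1(\tau)$. Since $p_1$ increases, $\hat g$ is convex, and $L_\tau(\cdot,0)$ is tangent to it. Therefore $L_\tau\le\hat u$, with equality on the segment from $B(\tau)$ to $(\xi(\tau),0)$.

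The two ends of this segment move strictly monotonically along the boundary of the convex set $\Omega^+$. Hence, up to a null set, $\Omega^+$ splits into two parts.

1. The triangle $T$ with base $I\times\{0\}$ and apex $(0,1)$. Here $\hat u=y-1$.
2. The ruled part $R$, parametrized by $Z=(1-\lambda)B(\tau)+\lambda(\xi(\tau),0)$ with $0\le\lambda\le1$. Here $\hat u=\lambda\hat g(\xi(\tau))$ and $\nabla\hat u=p(\tau)$, and
$$dx\,dy=j\,d\lambda\,d\tau,\qquad j=w\,\big[(1-\lambda)\varrho+\lambda\xi'\big],\qquad \nabla\tau=\frac wj\,n. \tag{8}$$

In formulas on $R$, the quantities $w,\omega,B,\xi,\dots$ are evaluated at $\tau$. The function $\hat u$ is even in $y$ and vanishes on $\partial\Omega$. Its resistance is
$$\mathcal J(\hat u)=\frac{|I|}{1+\delta}+\int_{\ell_-}^{\ell_+}f(p)\,w\,(\varrho+\xi')\,d\tau.$$

**Theorem 2.** *For all $\kappa\ge1$ and $M_0>1$ there are $a_0,c>0$ with the following property. If $w$ satisfies (1), $a\ge a_0$ and $M\in[M_0,\infty]$, then*
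$$\mathcal J(u)\ge\mathcal J(\hat u)+c\,\|u-\hat u\|_{L^1(\Omega)}^2\qquad\text{for all }u\in\hat C. \tag{9}$$
*In particular, for $M<\infty$ the function $M\hat u(x/a,y)$ is the unique solution of Newton's problem with base $\Omega_a$ and height $M$. For $M=\infty$, the function $\hat u(x/a,y)$ is the unique solution of the limiting problem.*

The proof occupies the next two sections.

## 4 First Variation and Symmetrization

Let $\mathcal D$ be the set of $u\in\hat C$ which are continuous on $\Omega$, vanish on $\partial\Omega$, and are strictly convex in $y$. We work in $\mathcal D$ and pass to $\hat C$ at the very end.

We first show that the first variation of $\mathcal J$ at $\hat u$ is a sum of nonnegative terms. Put $A=\nabla f(\nabla\hat u)$ on $\Omega^+$.

**Lemma 3.** *Let $U\in\hat C$ be continuous and vanish on $\partial\Omega$. On $R$ define*
$$S=(Z-B)\cdot\nabla U(Z)-U(Z),\qquad \Lambda=\frac{|f_2(p)|\,\xi'}{j}.$$
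*Then $S\ge0$, $\Lambda\asymp1/w$, and*
$$\int_{\Omega^+}A\cdot\nabla(U-\hat u)=\int_R\Lambda S+|f_2(0,1)|\int_I\big(U(x,0)+1\big)\,dx.$$

*Proof.* The tangent plane of $U$ at $Z$ lies below $U(B)=0$, so $S\ge0$. The bound on $\Lambda$ follows from (6) and (8).

The field $A$ is constant on $T$. On $R$, formulas (3), (4) and (8) give
$$\operatorname{div}A=f''(p)(p',\nabla\tau)=\frac{kPw}{\varrho j}\,f''(p)(n,n)=2\Lambda.$$
Moreover, $A$ is bounded, and it is continuous across the sides of $T$. We apply the divergence theorem with $\varphi=U-\hat u$. The two corners of $\Omega$ are cut off by rulings whose lengths tend to zero, so they do not contribute. Since $\varphi=0$ on $\partial\Omega$, we get
$$\int_{\Omega^+}A\cdot\nabla\varphi=\int_{\ell_-}^{\ell_+}|f_2(p)|\,\xi'\Big(\varphi|_{\lambda=1}-2\int_0^1\varphi\,d\lambda\Big)d\tau+|f_2(0,1)|\int_I\varphi(x,0)\,dx.$$
Since $\hat u$ is linear in $\lambda$, we have $S=\lambda\,\partial_\lambda\varphi-\varphi$. Thus the expression in parentheses equals $\int_0^1S\,d\lambda$. ∎

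Next we estimate the remainder of the linearization. By (6), the values of $\nabla\hat u$ on $\Omega^+$ lie in a rectangle $\mathcal P=\{|p_1|\le C_0,\ 1\le p_2\le C_0\}$.

**Lemma 4.** *There are $c_1,C_1,N>0$ such that the following holds for small $\varepsilon$. If $p\in\mathcal P$, $q\in\mathbb R\times[0,\infty)$ and $\Delta=q-p$, then*
$$\min(f(q),N)\ge f(p)+\nabla f(p)\cdot\Delta+c_1h(\Delta_2)-C_1\varepsilon\,h(\Delta_1).$$

*Proof.* Denote the right-hand side by $\Phi$, and let $F(\alpha,t)=1/(\alpha+t^2)$. For $0\le\alpha\le(1+M_0^{-2})/2<1$ we have
$$F(\alpha,q_2)-F(\alpha,p_2)-F_t(\alpha,p_2)\Delta_2=\frac{\Delta_2^2\,(2p_2q_2+p_2^2-\alpha)}{(\alpha+q_2^2)(\alpha+p_2^2)^2}\ge3c_1h(\Delta_2) \tag{10}$$
with a suitable $c_1$. We may assume that $c_1\le|f_2|$ on $\mathcal P$. Then
$$f(p)+f_2(p)\Delta_2+c_1h(\Delta_2)\le C,\qquad |f_1(p)|\le C\varepsilon^2. \tag{11}$$
Fix a small constant $\beta>0$.

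First, let $\varepsilon|q_1|\le\beta$. Put $\alpha=\delta+\varepsilon^2q_1^2$ and $\alpha_0=\delta+\varepsilon^2p_1^2$. Then (10) applies, and $\alpha-\alpha_0=\varepsilon^2(2p_1\Delta_1+\Delta_1^2)$. Convexity of $F$ in $\alpha$ gives
$$F(\alpha,p_2)\ge f(p)+f_1(p)\Delta_1-\varepsilon^2\Delta_1^2.$$
Replacing $F_t(\alpha,p_2)$ by $f_2(p)$ in (10) causes an error of at most $C|\alpha-\alpha_0||\Delta_2|$. For $|\Delta_2|\ge1$ this is at most $c_1h(\Delta_2)$, provided $\beta$ and $\varepsilon$ are small. For $|\Delta_2|\le1$ it is at most $C\varepsilon^2(\Delta_1^2+\Delta_2^2)$. Finally, $\varepsilon|\Delta_1|\le1$ implies $\varepsilon^2\Delta_1^2\le\varepsilon h(\Delta_1)$. Hence $f(q)\ge\Phi$ if $C_1$ is large.

Second, let $\varepsilon|q_1|>\beta$. Then $|\Delta_1|\ge\beta/(2\varepsilon)\ge1$, and (11) gives $\Phi\le C+(C\varepsilon-C_1)\varepsilon|\Delta_1|\le0$ for large $C_1$.

It also follows from (11) that $\Phi$ is bounded above by a constant $N$. ∎

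Lemma 4 requires $q_2\ge0$. To treat non-symmetric competitors, we split the graph into two sheets and transfer both to $\Omega^+$.

Let $u\in\mathcal D$. Put $g(x)=\min_yu(x,y)$, and let $y_0(x)$ be the point where the minimum is attained. For $g(x)\le z\le0$ write
$$\{y:u(x,y)\le z\}=[-Y_-(x,z),\,Y_+(x,z)].$$
The functions $Y_\pm$ are concave, and strictly increasing in $z$. So is $Y=(Y_++Y_-)/2$. The Steiner symmetrization $U$ of $u$ is defined by $U(x,\pm Y(x,z))=z$. It satisfies the assumptions of Lemma 3, and $U(x,0)=g(x)$.

For almost every $(x,y)\in\Omega^+$ we define, with $z=U(x,y)$,
$$\eta_\pm=Y_\pm(x,z),\qquad \theta_\pm=\partial_y\eta_\pm=\frac{\partial_zY_\pm}{\partial_zY},\qquad q^\pm=\frac{(-\partial_xY_\pm,\,1)}{\partial_zY_\pm}.$$
Thus $q^+$ is the gradient of $u$ at $(x,\eta_+)$, and $q^-$ is the gradient of the reflected function $u(x,-y)$ at $(x,\eta_-)$. We have $\theta_\pm>0$ and $q_2^\pm>0$. With all sums taken over the two signs,
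$$\sum\eta_\pm=2y,\qquad \sum\theta_\pm=2,\qquad \sum\theta_\pm q^\pm=2\nabla U,\qquad \theta_\pm q_2^\pm=\partial_yU. \tag{12}$$
Put $\bar f=\min(f,N)$. The substitution $y\mapsto\eta_\pm$ yields
$$\int_\Omega\bar f(\nabla u)=\int_{\Omega^+}\sum\theta_\pm\bar f(q^\pm).$$

We introduce
$$\Delta^\pm=q^\pm-\nabla\hat u,\qquad H_i=\int_{\Omega^+}\sum\theta_\pm h(\Delta_i^\pm),\qquad E=H_2+\int_R\frac Sw+\int_I(g+1)\,dx,$$
where $S$ is formed with $U$. The three terms of $E$ are nonnegative. They are finite, because a bounded convex function has an integrable gradient and because of Lemma 3.

Apply Lemma 4 to $q^\pm$, multiply by $\theta_\pm$, add and integrate. By (12) and Lemma 3,
$$\int_\Omega\bar f(\nabla u)-\mathcal J(\hat u)\ge2\int_{\Omega^+}A\cdot\nabla(U-\hat u)+c_1H_2-C_1\varepsilon H_1\ge cE-C_1\varepsilon H_1. \tag{13}$$

The quantity $E$ controls both the asymmetry of $u$ and its distance from $\hat u$.

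**Lemma 5.** *We have $\int|y_0|\,dx+\|u-\hat u\|_{L^1(\Omega)}\lesssim\sqrt E+E$.*

*Proof.* Let $e(x)=\int_0^{w(x)}\sum\theta_\pm|\Delta_2^\pm|\,dy$. The Cauchy–Schwarz inequality gives $\int e\,dx\lesssim\sqrt{H_2}+H_2$. From (12) and $\partial_y\hat u\ge1$ we obtain
$$|\theta_+-\theta_-|\le\sum\theta_\pm|\Delta_2^\pm|,\qquad \partial_y(U-\hat u)=\frac12\sum\theta_\pm\Delta_2^\pm.$$
At $y=w(x)$ we have $\eta_\pm=y$ and $U=\hat u$. Hence $|\eta_\pm-y|\le e(x)$ and $|U-\hat u|\le e(x)$ on $\Omega^+$. In particular, $|y_0(x)|=|\eta_+(x,0)|\le e(x)$. Since $\hat u$ is Lipschitz and even in $y$,
$$\|u-\hat u\|_{L^1(\Omega)}=\int_{\Omega^+}\sum\theta_\pm\,|U(x,y)-\hat u(x,\eta_\pm)|\lesssim\int e\,dx.\qquad∎$$

## 5 Optimality in the Class of all Convex Bodies

In view of (13), it remains to prove $H_1\lesssim E$. We treat $R$ and $T$ separately.

### 5.1 The ruled part

Here the estimate is pointwise and comes from the curvature of the base.

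**Lemma 6.** *Almost everywhere on $R$,*
$$\sum\theta_\pm h(\Delta_1^\pm)\lesssim\sum\theta_\pm h(\Delta_2^\pm)+\frac Sw.$$

*Proof.* Put $S^\pm=q^\pm\cdot\big((x,\eta_\pm)-B(\tau)\big)-U(x,y)$. By (12), $\sum\theta_\pm S^\pm=2S$.

Fix one sheet and drop the sign. Its tangent plane is nonpositive at every point $B(\tau+t)$ of the base. Therefore
$$S^\pm\ge q\cdot\big(B(\tau+t)-B(\tau)\big)\ge Dt-\frac\kappa2q_2t^2,\qquad D=q_1-\omega q_2=\Delta_1-\omega\Delta_2.$$
We choose $t=c\,w\operatorname{sign}(D)\min(|D|/q_2,1)$, with $c\le1/\kappa$ so small that $\tau+t\in[\ell_-,\ell_+]$. This gives
$$\min\big(D^2/q_2,\,|D|\big)\lesssim S^\pm/w.$$
If $q_2\le2C_0$ or $|D|\ge q_2$, the left-hand side is $\gtrsim h(D)$. In the remaining case, $h(D)\le q_2\le2h(\Delta_2)$. Hence $h(D)\lesssim h(\Delta_2)+S^\pm/w$ in all cases, and the same bound holds for $h(\Delta_1)$. It remains to multiply by $\theta_\pm$ and add. ∎

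### 5.2 The triangle

On $T$ we have $\Delta^\pm=(q_1^\pm,\,q_2^\pm-1)$, and there is no term like $S$ in $E$. Instead, we use the partial Legendre transforms
$$\mu_s(x)=\min_y\big(u(x,y)-sy\big).$$
They are convex in $x$ and concave in $s$, and $\mu_0=g$. Write $d(x)=\operatorname{dist}(x,\partial I)$.

A direct minimization in $y$ shows that
$$\mu_{\pm1/2}=g\mp\frac{y_0}2-\zeta_\pm, \tag{14}$$
where
$$\zeta_+=\int_{y_0}^{w(x)}\Big(\frac12-u_y\Big)_+dy,\qquad \zeta_-=\int_{-w(x)}^{y_0}\Big(\frac12+u_y\Big)_+dy.$$
The integrands are at most $1/2$. They vanish unless $q_2^\pm<1/2$, in which case $h(\Delta_2^\pm)\ge1/4$. Hence
$$\int_I(\zeta_++\zeta_-)\,dx\le2H_2. \tag{15}$$

**Lemma 7.** *For $\psi\in\{g,\mu_{1/2},\mu_{-1/2}\}$ we have $\int_Id\,\min(\psi'^2,1)\,dx\lesssim E$.*

*Proof.* Let $x_c$ be the midpoint of $I$. For a convex function $\psi$ and $\chi\in\partial\psi(x_c)$, put
$$V(\psi)=\int_I\psi\,dx-|I|\psi(x_c)=\int_I\big(\psi-\psi(x_c)-\chi(x-x_c)\big)\,dx=\int_Id\,|\psi'-\chi|\,dx.$$
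The functional $V$ is nonnegative and additive, and it vanishes on constants.

Averaging $\psi(x_c)\ge2\psi(x_c+t)-\psi(x_c+2t)$ over $0<t<|I|/4$ gives $V(\psi)\lesssim\|\psi\|_{L^1(I)}$. The affine function $\psi(x_c)+\chi(x-x_c)$ has $L^1$ norm at most $\|\psi\|_{L^1(I)}+V(\psi)$. So $|\chi|\lesssim\|\psi\|_{L^1(I)}$ as well.

Now $\|g+1\|_{L^1(I)}\le E$. By (14), (15) and Lemma 5,
$$\|\mu_{1/2}+\mu_{-1/2}+2\|_{L^1(I)}\lesssim E,\qquad \|\mu_{\pm1/2}+1\|_{L^1(I)}\lesssim\sqrt E+E.$$
The first bound gives $V(\mu_{1/2})+V(\mu_{-1/2})\lesssim E$. Thus each of the three functions satisfies $V(\psi)\lesssim E$ and $|\chi|\lesssim\sqrt E+E$. The latter implies $\min(\chi^2,1)\lesssim E$. The claim now follows from
$$\min(\psi'^2,1)\le2\min(\chi^2,1)+2|\psi'-\chi|.\qquad∎$$

**Lemma 8.** *We have $\int_T\sum\theta_\pm h(q_1^\pm)\lesssim E$.*

*Proof.* By reflection, it suffices to consider the sheet $+$. Write $T=\{x\in I,\ 0\le y\le b(x)\}$ and note that $b\lesssim d$. In the original coordinates, $T$ corresponds to
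$$G=\{(x,y):x\in I,\ y_0(x)<y<\eta_+(x,b(x))\}.$$
The vertical sections of $G$ have length at most $2b(x)\lesssim d(x)$. With $v=u_y-1$ we have $\int_Gh(v)\le H_2$, and we must prove $\int_Gh(u_x)\lesssim E$.

The tangent planes of $u$ are nonpositive at the corners $(\ell_\pm,0)$, and $I$ is at distance $\asymp1$ from $\ell_\pm$. Therefore $|u_x|\lesssim1+u_y$ on $G$. Where $|v|\ge1/2$, this gives $h(u_x)\lesssim h(v)$. On the remaining set $G'=G\cap\{|v|<1/2\}$ it gives $h(u_x)\lesssim\min(u_x^2,1)$.

Let $\bar v(x,y)$ be the mean value of the negative part $v_-(x,\cdot)$ over $(y_0(x),y)$. Since $v_-\le1$, we have $v_-^2\le h(v)$. Hardy's inequality on vertical lines therefore yields
$$\int_G\bar v^2\le4H_2,\qquad\text{and clearly}\qquad\int_{G'}v^2\le H_2. \tag{16}$$

Fix a point $(x,y)\in G'$ with $\nabla u(x,y)=(q_1,s)$, so that $1/2<s<3/2$. Then
$$\mu_s(x)=u(x,y)-sy=g(x)-sy_0(x)-\zeta,\qquad \zeta=\int_{y_0(x)}^y\big(s-u_y(x,t)\big)\,dt\lesssim d(x)\,(|v|+\bar v).$$
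By (14), $y_0\le2(g-\mu_{1/2})$, and hence
$$\mu_s(x)\ge(1-2s)\,g(x)+2s\,\mu_{1/2}(x)-\zeta.$$
On the other hand, concavity in $s$ gives, at every $x'\in I$,
$$\mu_s(x')\le(1-2s)\,g(x')+2s\,\mu_{1/2}(x').$$

The number $q_1$ is a subgradient of $\mu_s$ at $x$. We take $x'=x\pm d(x)/2$, with the sign of $q_1$. Using $1-2s<0$ and the convexity of $g$ and $\mu_{1/2}$, we obtain
$$|q_1|\,\frac{d(x)}2\le\mu_s(x')-\mu_s(x)\le\frac{d(x)}2\Big(2|g'(x)|+3|\mu_{1/2}'(x')|\Big)+\zeta.$$
Consequently, almost everywhere on $G'$,
$$\min(u_x^2,1)\lesssim\min\big(g'(x)^2,1\big)+\sum_\pm\min\Big(\mu_{1/2}'\big(x\pm\tfrac12d(x)\big)^2,1\Big)+v^2+\bar v^2.$$
We integrate over $G'$. The maps $x\mapsto x\pm d(x)/2$ are bi-Lipschitz on $I$ and change $d$ by a bounded factor. Thus Lemma 7 and (16) complete the proof. ∎

### 5.3 Proof of Theorem 2

Let $u\in\mathcal D$. Lemmas 6 and 8 give $H_1\lesssim E$. For small $\varepsilon$, the right-hand side of (13) is therefore $\gtrsim E$. Since $\|u-\hat u\|_{L^1}\lesssim1$, Lemma 5 gives $\|u-\hat u\|_{L^1}^2\lesssim E$. Hence
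$$\int_\Omega\bar f(\nabla u)\ge\mathcal J(\hat u)+c\,\|u-\hat u\|_{L^1(\Omega)}^2. \tag{17}$$

Now let $u\in\hat C$ be arbitrary, and let $\gamma$ be the Minkowski functional of $\Omega$. Put
$$u_i=\Big(1-\frac1i\Big)\max\big(u,\ i(\gamma-1)\big)-\frac1i\sqrt{w(x)^2-y^2},\qquad i\in\mathbb N.$$
The square root is the geometric mean of the nonnegative concave functions $w(x)\pm y$. It is therefore concave, and it is strictly concave in $y$. Thus $u_i\in\mathcal D$.

In the interior of $\Omega$ we have $u_i\to u$, and so $\nabla u_i\to\nabla u$ almost everywhere. Since $\bar f$ is bounded and continuous, (17) passes to the limit. As $f\ge\bar f$, we obtain (9). Two closed convex functions which agree almost everywhere coincide, so the minimizer is unique. ∎

## 6 Comparison with the Solutions Suggested in the Literature

### 6.1 The class $E_M$ and conical parts

The bodies of [10] for the disc contain conical parts adjacent to the ends of the nose, and this is how they were excluded in [9]. System (3) shows why our bodies have no such parts.

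At $\tau=0$, the number $|m|$ is the distance of an end of the nose from the origin, and
$$K(0)>0\iff(3-\delta)\,m^2>(1+\delta)\,\varepsilon^2.$$
For $\varepsilon=1$, the opposite inequality $K(0)<0$ reads $(3m^2-1)/(1+m^2)<\delta$. This is exactly the non-optimality criterion of [9], applied to the generator of the cone that bounds the triangle. For the disc with $M=\infty$, the value reported in [9] is $m\approx0.530<1/\sqrt3$. Then (3) would give $\xi'(0)<0$, which is incompatible with convexity. Stretching the base decreases $\varepsilon$ and reverses this sign.

*Thus the ansatz of [10], which fails for the disc, gives the exact global minimizer for elongated lenses.*

### 6.2 Structure of the solution

The nose $\{\hat u=-1\}$ is the nondegenerate segment $I\times\{0\}$. This is the screwdriver shape observed numerically for tall bodies over the disc [6, 14].

The function $\hat u$ is Lipschitz, and it is $C^1$ in the interior of $\Omega$ away from the axis $y=0$. Across the axis, $\partial_y\hat u$ jumps by at least $2$. So the singular set is closed in the interior of $\Omega$ and nowhere dense, as conjectured in [12].

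Theorem 2 applies to any solution given by Proposition 1, and different values of $\xi(0\pm)$ give different noses. Hence there is exactly one admissible initial value on each side. By the proof of Proposition 1, it can be found by bisection, according to the side through which the solution leaves the strip (5).

### 6.3 Range of the theorem

The constant $a_0$ depends on $w$ only through $\kappa$. For instance, take the intersection of two equal discs with half-width $1$ and half-length $a$. Its rescaled profile satisfies $-w''\to2$ uniformly as $a\to\infty$. Therefore Theorem 2 covers all sufficiently long circular lenses.

The bound $1$ in the assumption $M_0>1$ cannot be lowered. For $M<1$, a body of the above form has slope $M\in(0,1)$ on its triangles, so it is not optimal by [3].

The corners of the base are used through the boundedness of $w'$. At a smooth end, as for an ellipse, $w'$ is unbounded, and our treatment of $\varepsilon^2p_1^2$ in (2) as a small perturbation breaks down. Such bases, and in particular the disc, remain open.

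## References

1. F. Brock, V. Ferone, B. Kawohl. A symmetry problem in the calculus of variations. *Calc. Var.* 4 (1996), 593–599.
2. G. Buttazzo. The problem of minimal resistance, old and new. arXiv:2511.01041.
3. G. Buttazzo, V. Ferone, B. Kawohl. Minimum problems over sets of concave functions and related questions. *Math. Nachr.* 173 (1995), 71–89.
4. G. Buttazzo, B. Kawohl. On Newton's problem of minimal resistance. *Math. Intelligencer* 15(4) (1993), 7–12.
5. G. Carlier, T. Lachand-Robert. Representation of the polar cone of convex functions and applications. *J. Convex Anal.* 15 (2008), 535–546.
6. T. Lachand-Robert, É. Oudet. Minimizing within convex bodies using a convex hull method. *SIAM J. Optim.* 16 (2005), 368–379.
7. T. Lachand-Robert, M. A. Peletier. Newton's problem of the body of minimal resistance in the class of convex developable functions. *Math. Nachr.* 226 (2001), 153–176.
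8. P.-L. Lions. Identification du cône dual des fonctions convexes et applications. *C. R. Acad. Sci. Paris Sér. I* 326 (1998), 1385–1390.
9. L. Lokutsievskiy, G. Wachsmuth, M. Zelikin. Non-optimality of conical parts for Newton's problem of minimal resistance in the class of convex bodies and the limiting case of infinite height. arXiv:2009.12128.
10. L. V. Lokutsievskiy, M. I. Zelikin. The analytical solution of Newton's aerodynamic problem in the class of bodies with vertical plane of symmetry and developable side boundary. *ESAIM Control Optim. Calc. Var.* 26 (2020), article 15.
11. A. Plakhov. A note on Newton's problem of minimal resistance for convex bodies. arXiv:1908.01042.
12. A. Plakhov. A solution to Newton's least resistance problem is uniquely defined by its singular set. arXiv:2109.14207.
13. A. Plakhov, V. Protasov. Local minima in Newton's aerodynamical problem and inequalities between norms of partial derivatives. arXiv:2405.05415.
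14. G. Wachsmuth. The numerical solution of Newton's problem of least resistance. *Math. Program.* 147 (2014), 331–350.
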